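\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newcommand{\RR}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\ek}{{\rm e}_k}
\newcommand{\eo}{{\rm e}_1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\pa}{\partial}
\newcommand{\lam}{\lambda}
\newcommand{\lsl}{\frac{\lambda_s}{\lambda}}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\DD}{\mathcal D}
\newcommand{\II}{\mathcal I}
\newcommand{\LL}{\mathsf L}
\newcommand{\rr}{\mathsf r}
\newcommand{\step}[2]{\smallskip\noindent\textbf{step #1.} #2.}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Colliding log--log bubbles]{Colliding log--log bubbles\\ for the mass critical NLS}
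\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the focusing cubic Schr\"odinger equation $i\pa_tu+\Delta u+|u|^2u=0$ in the plane, with ground state $Q$. For every $K\ge2$ we construct finite energy solutions in which $K$ strongly interacting copies of $Q$ collide at the origin at a finite time $T$, at the log--log speed:
\[
\|\nabla u(t)\|_{L^2}\approx\sqrt{\frac{\log|\log(T-t)|}{T-t}},\qquad
|u(t)|^2\rightharpoonup K\|Q\|_{L^2}^2\delta_0+|u^*|^2,\quad u^*\neq0 .
\]
Neighboring bubbles are $(2+o(1))\log\log|\log(T-t)|$ widths apart. The collision constructed by Martel and Rapha\"el is a threshold solution which does not radiate. The collisions obtained here radiate, and they occur with codimension at most one among $H^1$ data with the symmetries of the regular $K$--gon: they meet every curve of data close to an explicit one. The data can be smooth and compactly supported, with energy of any sign.
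\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting}
This paper is about singularity formation for the equation
\begin{equation}\label{nls}
i\pa_tu+\Delta u+|u|^2u=0,\qquad u(0)=u_0\in H^1(\RR^2).
\end{equation}
The Cauchy problem is locally well posed, and a solution can cease to exist at a finite time $T$ only if $\|\nabla u(t)\|_{L^2}\to\infty$ as $t\uparrow T$; see \cite{Ca}. The mass $\|u\|_{L^2}^2$, which is invariant under the scaling of the equation, and the energy
\[
E=E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4
\]
are constant in time. Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ and set $M=\|Q\|_{L^2}^2$. Solutions of mass less than $M$ are global \cite{We83} and scatter \cite{Do}. At mass $M$, finite time blow up occurs only for the pseudo--conformal transforms of the solitary wave \cite{Me93}.

\subsection{Single bubble blow up dynamics}
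For masses slightly above $M$, the singularity is described by the work of Merle and Rapha\"el \cite{MR05,MR04,Ra,MR05b,MR06}; see also Perelman \cite{Pe} in dimension one. A solution which blows up concentrates one copy of $Q$, at a scale $\lam(t)$ which satisfies either $\lam(t)\lesssim T-t$ or the \emph{log--log law}
\begin{equation}\label{loglog}
\lam(t)\sim\sqrt{\frac{2\pi(T-t)}{\log|\log(T-t)|}} .
\end{equation}
The second alternative holds on an open set of data, which contains those of negative energy. The solutions of Bourgain and Wang \cite{BW} belong to the first alternative and are unstable \cite{MRS}. The mechanism behind \eqref{loglog} is dissipative: the bubble has a small excess of mass, which it radiates at an exponentially slow rate.

\subsection{Multi bubble blow up dynamics}
Less is known for large mass. Zhang \cite{Zh} recently proved that an $H^1$ solution which blows up in finite time concentrates at finitely many points, each of which receives a mass at least $M$. Kwak and Kwon \cite{KK} excluded self--similar blow up and obtained a log--log bound for radial solutions. These results leave open what can happen \emph{at} one blow up point.

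Bubbles which concentrate at distinct points interact weakly. They exist both at the pseudo--conformal speed \cite{Me90,RSZ} and at the log--log speed \cite{PR,Fan}. The first collision at a single point was found by Martel and Rapha\"el \cite{MaRa}. It involves $K$ bubbles on a regular polygon and has speed $|\log(T-t)|/(T-t)$. It is a threshold object: its mass is exactly $KM$, it leaves no radiation, and it is built backwards from the singular time. The authors of \cite{MaRa} point to the search for stable strongly interacting blow up as an important problem. Since the only known stable mechanism is \eqref{loglog}, one is led to ask whether log--log bubbles can collide, and how exceptional this is. To our knowledge, no such collision was known.

\subsection{Main results}
Fix $K\ge2$ and let $\ek\in\RR^2$, $1\le k\le K$, be the unit vector of angle $2\pi(k-1)/K$. Let $H^1_K$ be the space of $H^1$ functions invariant under the rotation of angle $2\pi/K$ and the reflection $x_2\mapsto-x_2$. It is preserved by the flow.

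\begin{theorem}[Log--log collisions]\label{thm}
Let $K\ge2$ and $\alpha>0$. There exist $r_0>0$ and a continuous curve $\sigma\in[-1,1]\mapsto\varphi_\sigma\in H^1_K$ of smooth functions, with $E(\varphi_\sigma)=0$ and $KM<\|\varphi_\sigma\|_{L^2}^2<KM+\alpha$, such that the following holds. Every continuous curve $\sigma\mapsto\tilde\varphi_\sigma\in H^1_K$ with
\[
\sup_\sigma\|\tilde\varphi_\sigma-\varphi_\sigma\|_{H^1}<r_0
\]
passes through an initial datum whose solution $u$ blows up at a finite time $T$ in the following way. There are $C^1$ functions $\lam,z,\gamma$ and a nonzero $u^*\in L^2$ such that, with $x_k(t)=\lam(t)z(t)\ek$ and as $t\uparrow T$,
\begin{equation}\label{t1}
u(t)-e^{i\gamma(t)}\sum_{k=1}^K\frac1{\lam(t)}Q\Big(\frac{\cdot-x_k(t)}{\lam(t)}\Big)\to u^*\ \text{ in }L^2,\qquad x_k(t)\to0,
\end{equation}
\begin{equation}\label{t2}
\frac1C\le\lam(t)\sqrt{\frac{\log|\log(T-t)|}{T-t}}\le C,\qquad
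\lam(t)\|\nabla u(t)\|_{L^2}\to\sqrt K\,\|\nabla Q\|_{L^2},
\end{equation}
\begin{equation}\label{t3}
\frac{|x_1(t)-x_2(t)|}{\lam(t)}\sim2\log\log|\log(T-t)| .
\end{equation}
The constant $C$ depends only on $K$.
\end{theorem}

\begin{corollary}[Smooth data of any energy sign]\label{cor}
For all $K\ge2$ and $\alpha>0$, there are data in $C_c^\infty(\RR^2)$, with mass in $(KM,KM+\alpha)$, whose solutions satisfy \eqref{t1}--\eqref{t3}. Their energy can be chosen negative, zero or positive.
\end{corollary}

\noindent\emph{Comments on the main results.}

\smallskip
\noindent\emph{1. Stability.} The theorem says that these collisions have codimension at most one in $H^1_K$: a small perturbation cannot remove them from a one parameter family of data. Neither the mass nor the energy has to be tuned. The one adjusted parameter is the size of the polygon, which is a true unstable direction of the reduced dynamics (Sect.~\ref{s:formal}). We therefore do not expect this regime to be open, and the problem of \cite{MaRa} in its strict form remains unsolved. We do not prove that the colliding data form a manifold, and we do not follow the solutions which leave the regime.

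\smallskip
\noindent\emph{2. Strong interaction.} By \eqref{t3}, the whole cluster is much smaller than the self--similar scale $\sqrt{T-t}$. The bubbles stay together because their mutual attraction balances, at leading order, the repulsion created by the self--similar contraction. In particular, the log--log speed does not imply that a blow up point carries a single quantum of mass.

\smallskip
\noindent\emph{3. Method.} The backward construction of \cite{MaRa} is not suited to a solution which keeps radiating, so we work forward in time. The single bubble theory uses self--similar profiles of exponential accuracy and a virial identity centered at the bubble. Neither is available here. We use the rough ansatz of \cite{MaRa} and two new tools. The first is a monotonicity formula for $u$ itself, whose error is exponentially small although no profile appears in it (Proposition~\ref{p:mono}). It replaces the virial and flux estimates of \cite{MR05,MR06}, which inspired it. The second states that radiation cannot be trapped between the bubbles (Proposition~\ref{p:quasi}). The lower bound on the emission comes from a convexity identity of \cite{EKPV}; Carleman estimates are also used in \cite{KK}. The method gives the order of $\lam$ but not the constant, which we expect to be that of \eqref{loglog}.

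\smallskip
\noindent\emph{4. Spectral input.} We use the spectral property \eqref{SP} of Merle and Rapha\"el, once, in Lemma~\ref{l:liou}. In dimension two its proof \cite{FMR} is numerically assisted. The single bubble theory rests on the same result.

\smallskip
\noindent\emph{5. Related work.} Multi--peaked collapsing waves in the plane are studied by non rigorous methods in \cite{CK}. For the parabolic Keller--Segel system, a collision of two collapsing solitons is constructed in \cite{CGMN}. Strong interactions in the spirit of \cite{MaRa} have recently been studied on the torus \cite{Ch} and for fractional equations \cite{Zhao}.

\subsection{Notation}
We write $\la f,g\ra=\re\int f\bar g$, $\|f\|=\|f\|_{L^2}$, $\la y\ra=(1+|y|^2)^{1/2}$ and $\Lambda f=f+y\cdot\nabla f$. Implicit constants depend only on $K$, and $A\approx B$ means $A\lesssim B\lesssim A$. Set
\[
\kappa=|\eo-{\rm e}_2|,\qquad \nu=\|yQ\|^2/M,\qquad L_+=-\Delta+1-3Q^2,\qquad L_-=-\Delta+1-Q^2 .
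\]
We fix a smooth $\theta:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

The following facts are classical; see \cite{We85} and \cite[Sect.~1.5]{MaRa}. One has $Q\approx\la y\ra^{-1/2}e^{-|y|}$. There is a radial $\rho$, with $|\rho|+|\nabla\rho|\lesssim\la y\ra^3Q$, such that
\begin{equation}\label{null}
L_-Q=0,\ \ L_+\Lambda Q=-2Q,\ \ L_-(|y|^2Q)=-4\Lambda Q,\ \ L_+\rho=\tfrac14|y|^2Q,\ \ L_+\nabla Q=0,\ \ L_-(yQ)=-2\nabla Q .
\end{equation}
Consequently
\begin{equation}\label{prod}
\la\rho,Q\ra=\tfrac18\nu M,\quad\la\Lambda Q,Q\ra=0,\quad\la\Lambda Q,|y|^2Q\ra=-\nu M,\quad\la\pa_1Q,y_1Q\ra=-\tfrac12M .
\end{equation}
For real $f_1,f_2\in H^1$ with $f_1\perp Q,yQ,|y|^2Q$ and $f_2\perp\rho,\nabla Q$,
\begin{equation}\label{coer}
\la L_+f_1,f_1\ra+\la L_-f_2,f_2\ra\gtrsim\|f_1\|_{H^1}^2+\|f_2\|_{H^1}^2 .
\end{equation}
The spectral property (\cite{MR05,FMR}, see also \cite{YRZ}) states that for real $f_1,f_2\in H^1$ with $f_1\perp Q,\Lambda Q,yQ$ and $f_2\perp\Lambda Q,\Lambda^2Q,\nabla Q$,
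\begin{equation}\label{SP}
H(f_1,f_2):=\int|\nabla f_1|^2+|\nabla f_2|^2+(Q\,y\cdot\nabla Q)(3f_1^2+f_2^2)\gtrsim\int|\nabla f_1|^2+|\nabla f_2|^2 .
\end{equation}

\subsection{Outline of the paper}
Sect.~\ref{s:2} introduces the ansatz and the bootstrap regime, and reduces the motion of the bubbles to a planar saddle. Sect.~\ref{s:3} contains the monotonicity formula. In Sect.~\ref{s:4} we show that the radiation leaves the cluster. In Sect.~\ref{s:5} we close the bootstrap and select the data by a connectedness argument. The log--log law and the convergence \eqref{t1} are proved in Sect.~\ref{s:6}.

\section{Approximate solution}\label{s:2}

\subsection{Ansatz and decomposition}
For large $z$, set $y^k=y-z\ek$ and
\[
Q_k=Q(y^k),\qquad W=\sum_kQ_k^2,\qquad\Upsilon=\sum_ke^{-|y^k|/2},\qquad\Omega(z)=\sum_{k\ne l}\int Q_kQ_l .
\]
Then, as $z\to\infty$,
\begin{equation}\label{Om}
Q_kQ_l\lesssim z^{-\frac12}e^{-\kappa z}\ \ (k\neq l),\qquad\Omega(z)\approx z^{\frac12}e^{-\kappa z},\qquad\Omega'(z)/\Omega(z)\to-\kappa .
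\end{equation}
The first bound follows from the decay of $Q$. For the others, write $Q*Q=G*(Q^3*Q^3)$, where $G=\frac r{4\pi}K_1(r)$ is the kernel of $(1-\Delta)^{-2}$. Both $G$ and $-G'$ are equivalent to $c\,r^{1/2}e^{-r}$ and $Q^3*Q^3\lesssim e^{-2r}$, so dominated convergence applies.

We take the ansatz of \cite{MaRa}, but leave $a$ free:
\[
P=\sum_kP_k,\qquad P_k(y)=\big[e^{i\Gamma_k}Q_a\big](y^k),\qquad Q_a=Q+a\rho,\qquad\Gamma_k(y)=-\beta\,\ek\cdot y-\tfrac b4|y|^2 .
\]
Thus $\beta>0$ corresponds to an inward motion. A solution in $H^1_K$ is decomposed as
\begin{equation}\label{dec}
u(t,x)=\frac{e^{i\gamma}}{\lam}(P+\e)(s,y),\qquad y=\frac x\lam,\qquad\frac{ds}{dt}=\frac1{\lam^2},
\end{equation}
where the six parameters $(a,\lam,z,\gamma,\beta,b)$ are fixed by
\begin{equation}\label{orth}
\la\e,Z_j(y^1)\ra=0\quad(1\le j\le6),\qquad Z=\big(i\rho,\,-i\Lambda Q,\,-i\pa_1Q,\,-Q,\,y_1Q,\,\tfrac14|y|^2Q\big).
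\end{equation}
The matrix $(\la iZ_j,Z_l\ra)$ is invertible by \eqref{prod}. We apply the implicit function theorem, with $\rr=\lam z$ as a coordinate in place of $z$. It shows that the decomposition exists and is locally unique as long as $|a|+|b|+|\beta|+z^{-1}+\|\e\|_{H^1}$ is small. The parameters are $C^1$ in time and continuous with respect to $u_0$. Since $\e\in H^1_K$, for every $k$,
\begin{equation}\label{orthk}
\re\e\perp(Q,\,yQ,\,|y|^2Q)(y^k),\qquad\im\e\perp(\rho,\,\Lambda Q,\,\nabla Q)(y^k).
\end{equation}
As $\int Q=-\int\Lambda Q\ne0$, the Poincar\'e and logarithmic Hardy inequalities give
\begin{equation}\label{hardy}
\|e^{-|y^k|/4}\e\|\lesssim\|\nabla\e\|,\qquad\|\e\|_{L^2(|y|\le R)}\lesssim R\sqrt{\log R}\,\|\nabla\e\|\quad(R\ge2z).
\end{equation}

\subsection{Formal resolution of the modulation system}\label{s:formal}
At leading order one has $\lam_s/\lam=-b$, $z_s=bz-2\beta$ and $b_s=a$, while $\beta$ varies slowly. The energy is negligible in rescaled variables, and this forces $\frac14K\nu Ma\simeq KM\beta^2-\Omega(z)$. In the variables
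\[
\zeta=\log\frac{KM\beta^2}{\Omega(z)},\qquad\xi=\frac{\sqrt{\kappa\nu}}2\,\frac{bz-2\beta}{\sqrt z\,\beta},\qquad X_\pm=\zeta\pm\xi,
\]
and after a change of time, the system becomes $\zeta'=\xi$, $\xi'=1-e^{-\zeta}$. The origin is a saddle with unstable coordinate $X_+$. It corresponds to a self--similar collapse of the polygon with $b=2\beta/z$. The radiation makes $\beta$ decay, but exponentially slowly in $1/b$, and this is invisible in the modulation equations.

\subsection{Bootstrap bounds}
Let $C_*$ be large, and then let $\beta_0>0$ be small. Put
\[
\NN=\|\nabla\e\|^2+\|\e\|_{L^2(|y|\le\beta^{-4/3})}^2 .
\]
We work under the bounds
\begin{equation}\label{BS}
\begin{gathered}
0<\beta\le C_*\beta_0,\qquad\|\e\|_{H^1}\le C_*\beta_0,\qquad|a|\le C_*\beta^2,\\
|X_\pm|\le1,\qquad\NN\le C_*\beta^2/z,\qquad\lam^2|E|\le\beta^3 .
\end{gathered}
\end{equation}
By \eqref{Om} they imply
\begin{equation}\label{BS2}
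\Omega(z)\approx\beta^2,\quad\kappa z=2|\log\beta|+O(\log|\log\beta|),\quad Q_kQ_l\lesssim\beta^2/z\ \ (k\ne l),\quad|b|\lesssim\beta/\sqrt z .
\end{equation}
Moreover $z$ changes by $O(1)$ when $\beta$ changes by a bounded factor. We take $\beta_0$ so small that $C_*\le z^{1/10}$. Implicit constants do not depend on $C_*$. We write $O^*(A)$ for $O(z^CA)$.

\begin{lemma}[Conservation laws]\label{l:stat}
Assume \eqref{BS}. Let $\chi,\vartheta:\RR^2\to[0,2]$ be equal to $1+O(\beta^{10})$ on $\{|y|\le\beta^{-1/3}\}$, with $|y|\vartheta$ bounded. Then
\begin{gather}
a=\tfrac4\nu\beta^2(1-e^{-\zeta})+O(\beta^2z^{-1/3}),\label{a}\\
\int\chi|P+\e|^2=KM(1+\beta^2)+\QQ_\chi+O(\beta^2/z),\qquad\QQ_\chi\approx\|\nabla\e\|^2+\int\chi|\e|^2,\label{mass}\\
\im\int\vartheta\,\overline{(P+\e)}\,y\cdot\nabla(P+\e)=-KMz\beta+\im\int\vartheta\,\bar\e\,y\cdot\nabla\e+O(\beta).\label{vir}
\end{gather}
\end{lemma}

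\begin{proof}
\step1{The profile} Let $\mathcal S(f)=2E(f)+\|f\|^2$. Since $Q$ is a critical point of $\mathcal S$ and $\mathcal S(Q)=M$, we have $\mathcal S(P_k)=M(1+\beta^2+\frac\nu4b^2)+O^*(\beta^4)$. Also
\begin{equation}\label{Sp}
-\Delta P_k+P_k-|P_k|^2P_k=\big[2i\beta\,\ek\cdot\nabla Q+ib\Lambda Q\big](y^k)+O^*\big(\beta^2\la y^k\ra^{9}Q_k\big),
\end{equation}
and by \eqref{BS2},
\begin{equation}\label{int}
\Big||P|^2P-\sum_k|P_k|^2P_k\Big|\lesssim\frac{\beta^2}z\Upsilon,\qquad|P^2-W|+\big||P|^2-W\big|\lesssim\beta\Upsilon .
\end{equation}
By \eqref{Sp}, the cross terms of $\mathcal S(P)$ are $O(\sum_{k\ne l}\int Q_k^3Q_l)+O^*(\beta^3)=O(\beta^2/z)$. Hence
\begin{equation}\label{SM}
\mathcal S(P)=KM(1+\beta^2)+O(\beta^2/z),\qquad\|P\|^2=KM+\tfrac14K\nu Ma+\Omega(z)+O^*(\beta^3).
\end{equation}

\step2{Proof of \eqref{a} and \eqref{mass}} The main term of \eqref{Sp} is orthogonal to $\e$ by \eqref{orthk}. Expanding, and using \eqref{int} and \eqref{hardy}, we get
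\[
2\lam^2E+\int\chi|P+\e|^2=\mathcal S(P)+\QQ_\chi+O^*(\beta^3),
\]
where
\[
\QQ_\chi=\int|\nabla\e|^2+\chi|\e|^2-W(2|\e|^2+\re\e^2)-\tfrac12|\e|^4 .
\]
Take a quadratic partition of unity subordinate to the balls $|y^k|<\kappa z/2$ and to the region where all $|y^k|>\kappa z/4$, with gradients $O(1/z)$. Apply \eqref{coer} in each ball, where \eqref{orthk} holds up to exponentially small errors. Since $\|\e\|_{L^4}^4\lesssim\|\e\|^2\|\nabla\e\|^2$, this gives the equivalence in \eqref{mass}, and \eqref{mass} follows from \eqref{SM}.

In the same way, as $\la Q_k,\e\ra=0$, we have $2\lam^2E=\mathcal S(P)-\|P\|^2+O(\beta\NN^{1/2}+\NN)$. With \eqref{SM} this is \eqref{a}.

\step3{Proof of \eqref{vir}} Each $P_k$ contributes $-Mz\beta-\frac12\nu Mb+O^*(\beta^3)$, and the cross terms are $O^*(\beta^2)$. Up to a negligible error, the term linear in $\e$ is $2\im\int\bar\e\Lambda P$. It is $O^*(\beta^2)$ by \eqref{orthk}, because $\Lambda P_k=[\Lambda Q+z\,\ek\cdot\nabla Q](y^k)+O^*(\beta\Upsilon)$.
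\end{proof}

\subsection{Control of the modulation equations}
Define
\[
\vec m=\Big(a_s,\ \lsl+b,\ z_s+\lsl z+2\beta,\ \gamma_s-1-\beta^2,\ \beta_s+b\beta,\ b_s+b^2-a\Big).
\]

\begin{lemma}[Modulation equations]\label{l:mod}
Assume \eqref{BS}. Then $|\vec m|\lesssim\beta^2z^{-1/3}$, and
\begin{equation}\label{eq}
i\e_s+\Delta\e-\gamma_s\e-i\lsl\Lambda\e+W(2\e+\bar\e)+|\e|^2\e=f,\qquad\|\la y\ra^2f\|=O^*(\beta^2).
\end{equation}
Moreover, with $\omega_*=2\beta\sqrt{\kappa z/\nu}$,
\begin{equation}\label{ode}
\frac{d\rr^2}{dt}=-4z\beta\,(1+O(\beta)),\qquad\Big|\frac1{\omega_*}\frac{dX_\pm}{ds}\mp X_\pm\Big|\le\frac45 .
\end{equation}
\end{lemma}

\begin{proof}
\step1{Equation of $\e$} Let $\mathcal E(f)=if_s+\Delta f-\gamma_sf-i\lsl\Lambda f+|f|^2f$. A direct computation shows that $\mathcal E(P_1)$ is the value at $y^1$ of $e^{i\Gamma_1}$ times
\begin{multline*}
im_1\rho-im_2\Lambda Q_a-im_3\pa_1Q_a+\Big(-m_4-\beta m_3+(m_5-\beta m_2-\tfrac b2m_3)y_1+(m_6-2bm_2)\tfrac{|y|^2}4\Big)Q_a\\
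+\Big(\Delta Q_a-Q_a+Q_a^3+\tfrac a4|y|^2Q_a\Big).
\end{multline*}
The last bracket is $O(a^2e^{-|y|/2})$ by \eqref{null}. Thus $\mathcal E(P_1)=(\vec m\cdot Z)(y^1)+O((\beta|\vec m|+a^2)\Upsilon)$, and the $\mathcal E(P_k)$ are obtained by rotation. The equation in \eqref{eq} holds with
\[
-f=\mathcal E(P)+2(|P|^2-W)\e+(P^2-W)\bar\e+2P|\e|^2+\bar P\e^2 .
\]

\step2{Estimate of $\vec m$} Differentiate \eqref{orth} in $s$. The terms coming from $\Delta\e-\e+Q_1^2(2\e+\bar\e)$ vanish by \eqref{null} and \eqref{orthk}. The motion of the center and the term $\lsl\Lambda\e$ combine into
\[
-\Big(z_s+\lsl z\Big)\la\e,\pa_1Z_j(y^1)\ra-\lsl\la\e,(\Lambda Z_j)(y^1)\ra=O\big((\beta+|\vec m|)\NN^{1/2}\big).
\]
The matrix $(\la iZ_j,Z_l\ra)$ is invertible, so \eqref{int} gives $|\vec m|\lesssim\beta^2/z+\beta\NN^{1/2}+\NN\lesssim\beta^2z^{-1/3}$. The bound on $f$ then follows from \eqref{int} and \eqref{hardy}.

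\step3{Proof of \eqref{ode}} First, $\frac d{dt}\rr^2=2z(m_3-2\beta)$. Next, put $v=bz-2\beta=O(\sqrt z\beta)$. Then
\[
z_s=v+O(z\beta^2),\qquad\beta_s=O(\beta^2),\qquad v_s=za+O(z^{2/3}\beta^2).
\]
By \eqref{Om} and \eqref{a}, we obtain $\zeta_s=\omega_*(\xi+o(1))$ and $\xi_s=\omega_*(1-e^{-\zeta}+o(1))$ as $\beta_0\to0$. Finally, $|1-e^{-\zeta}-\zeta|\le e-2<\frac34$ for $|\zeta|\le1$.
\end{proof}

\section{An exterior monotonicity formula}\label{s:3}

\subsection{The functional}
Let $T'\in\RR$, let $\mu$ and $N$ be large, and set $\tau=T'-t>0$ and $q=|x|^2/(\mu\tau)$. Define
\[
g(q)=c_N\int_0^qe^{-N(p-1)^2}dp\ \ \text{with }g(\infty)=1,\qquad\chi(q)=\int_q^\infty p\,g'(p)\,dp .
\]
Then $c_N\approx\sqrt N$, and the following properties are elementary:
\begin{equation}\label{g}
\begin{gathered}
g+g'+|\chi-1|\lesssim e^{-N/5}\ \ (q\le\tfrac12),\qquad\chi+qg'\lesssim e^{-N/5}\ \ (q\ge\tfrac32),\\
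qg'\lesssim Ng\ \ (q\ge\tfrac14),\qquad g\ge\tfrac13\ \ (q\ge1),\qquad q(1-g)\le\chi\le2 .
\end{gathered}
\end{equation}
We introduce
\[
I(t)=\mu\int\chi(q)|u|^2+4\im\int(1-g(q))\,\bar u\,x\cdot\nabla u,\qquad
\DD(t)=\int_{q\ge1}|\nabla u|^2+\frac1{\mu\tau}\int_{1\le q\le2}|u|^2 .
\]

\begin{proposition}[Monotonicity]\label{p:mono}
There is $c_0>0$ with the following property. Let $u$ be an $H^1$ solution of mass at most $KM+1$, and let $c_0^{-1}\le N\le c_0\mu$. At any time when
\begin{equation}\label{hyp}
\|u\|_{L^2(q\ge1/4)}^2+N\sqrt{\tau/\mu}\,\|u\|_{L^4(1/4\le q\le2)}^2\le c_0,
\end{equation}
one has
\[
I'\le16E-c_0\DD+Ce^{-N/5}\big(\|\nabla u\|^2+\tau^{-1}\big).
\]
\end{proposition}

\begin{proof}
\step1{An identity} Let $\phi=-\mu\tau\int_q^\infty(1-g)$. Then $\phi_t=\mu\chi$ and $\nabla\phi=2(1-g)x$, so $I=\frac d{dt}\int\phi|u|^2$. The virial identity with a time dependent weight reads
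\begin{equation}\label{virial}
I'=\int\phi_{tt}|u|^2+4\im(\bar u\,\nabla\phi_t\cdot\nabla u)+4\nabla^2\phi(\nabla u,\nabla\bar u)-\Delta^2\phi\,|u|^2-\Delta\phi\,|u|^4 .
\end{equation}
With $h=q^2g'$, we compute
\begin{gather*}
\phi_{tt}=-\frac\mu\tau h,\qquad\nabla\phi_t=-\frac{2qg'}\tau x,\qquad\nabla^2\phi=2(1-g)\,{\rm Id}-\frac{4g'}{\mu\tau}x\otimes x,\\
\Delta\phi=4-4(g+qg'),\qquad\Delta^2\phi=-\frac{16}{\mu\tau}h'' .
\end{gather*}
Since $x\cdot\nabla=2q\pa_q$, it follows that
\[
I'=16E-8\int g|\nabla u|^2-\frac1{\mu\tau}\int\big(h|8u_q+i\mu u|^2-16h''|u|^2\big)+4\int(g+qg')|u|^4 .
\]
Let $Yu=8u_q+i\mu u+4(h'/h)u$. In the variables $q$ and $\arg x$, the Lebesgue measure has constant density. Integrating by parts in $q$, we get
\[
\int h|8u_q+i\mu u|^2-16h''|u|^2=\int h|Yu|^2+16h(\log h)''|u|^2 ,
\]
and $h(\log h)''=-2(Nq^2+1)g'$. Therefore
\begin{equation}\label{id}
I'=16E-\int\Big(8g|\nabla u|^2+\frac h{\mu\tau}|Yu|^2\Big)+\frac{32}{\mu\tau}\int(Nq^2+1)g'|u|^2+4\int(g+qg')|u|^4 .
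\end{equation}

\step2{The dissipation} Pointwise, $\mu^2|u|^2\le2|Yu|^2+128|u_q|^2$ and $|u_q|^2\le\frac{\mu\tau}{4q}|\nabla u|^2$. Put $\underline h=\min(h,qg)$. Then the first integral in \eqref{id} is at least a fixed multiple of
\[
\mathcal B=\int g|\nabla u|^2+\frac\mu\tau\int\underline h\,|u|^2 .
\]
We have $\underline h\gtrsim1$ on $[1,1+N^{-1/2}]$. The Poincar\'e inequality in $q\in[1,2]$ thus gives $\DD\lesssim\mathcal B$. It remains to bound the last two integrals in \eqref{id} by $Cc_0\mathcal B$, up to the error allowed in the statement.

\step3{The remaining terms} By \eqref{g} and the Gagliardo--Nirenberg inequality, the region $q\le\frac12$ contributes to the error only. So does the term $qg'|u|^4$ on $q\ge\frac32$. For $q\ge\frac14$, \eqref{g} gives
\begin{equation}\label{hb}
q^2g'\lesssim N\underline h,\qquad qg'^2/g\lesssim N^2\underline h .
\end{equation}
Hence the quadratic term is $O(N^2\mu^{-2}\mathcal B)$.

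Let $\vartheta(q)$ be a cut--off which vanishes for $q\le\frac14$ and equals $1$ for $q\ge\frac12$. Apply $\|F\|\lesssim\|\nabla F\|_{L^1}$ to $F=\vartheta\sqrt g\,u^2$. By \eqref{hb},
\[
\int\vartheta^2g|u|^4\lesssim\|u\|_{L^2(q\ge1/4)}^2\int g|\nabla u|^2+|\nabla(\vartheta\sqrt g)|^2|u|^2\lesssim c_0\mathcal B+e^{-N/5}\tau^{-1}.
\]
Finally, let $F=\tilde\vartheta(q)\sqrt{g'/N}\,u$, where $\tilde\vartheta=1$ on $[\frac12,\frac32]$ and is supported in $[\frac14,2]$. By \eqref{g} and \eqref{hb}, $\|F\|^2\lesssim\frac\tau\mu\mathcal B$ and $\|\nabla F\|^2\lesssim\mathcal B$. So
\[
\int_{1/2\le q\le3/2}qg'|u|^4\lesssim N\|u\|_{L^4(1/4\le q\le2)}^2\|F\|\,\|\nabla F\|\lesssim c_0\mathcal B .\qedhere
\]
\end{proof}

\subsection{The functional in the bootstrap regime}
From now on, a subscript $1$ on $\beta$, $z$ or $s$ denotes the value at time $t_1$. We call $[t_1,t_2]$ a \emph{window} if \eqref{BS} holds on it and, for some $T'>t_2$,
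\begin{equation}\label{win}
\tfrac12\beta_1\le\beta\le2\beta_1,\qquad\tau\approx\lam^2z/\beta\qquad\text{on }[t_1,t_2].
\end{equation}
On a window $z=z_1+O(1)$, and $q=|y|^2/A^2$ with $A=\sqrt{\mu\tau}/\lam\approx\sqrt{\mu z/\beta}$.

\begin{lemma}\label{l:I}
On a window, let $|\log\beta_1|^2\le N\le c_0\mu$. Assume that $N=|\log\beta_1|^2$ or that $A\le\beta^{-5/4}$. Then $\II=I-\mu KM$ satisfies
\begin{gather}
\II=KM(\mu\beta^2-4z\beta)+\mu\QQ_\chi+O\big(\mu\beta^2/z+\beta+A\QQ_\chi\big),\label{I1}\\
\II(t)+c_0\int_{t_1}^t\DD\,dt'\le\II(t_1)+C\beta_1+Ce^{-N/5}(s-s_1).\label{I2}
\end{gather}
If $A\le\beta^{-5/4}$, then $\QQ_\chi\lesssim\NN+\beta^{10}$.
\end{lemma}

\begin{proof}
Since $A\gg\beta^{-1/3}$ and $e^{-N/5}\le\beta^{20}$, Lemma~\ref{l:stat} applies to $\chi$ and $\vartheta=1-g$. By \eqref{g}, $|y|(1-g)\le A\sqrt\chi$. This gives \eqref{I1}. The last assertion also follows from \eqref{g}.

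We check \eqref{hyp}. The first term is $O(C_*^2\beta_0^2)$. Up to the negligible contribution of $P$, the second is at most $NA\mu^{-1}\|\e\|_{L^4(|y|\le2A)}^2$. If $N=|\log\beta_1|^2$, then $NA/\mu=O^*(\beta^{-1/2})$ and $\|\e\|_{L^4}^2\lesssim\|\e\|\,\|\nabla\e\|\le\beta$. If $A\le\beta^{-5/4}$, then $NA/\mu\le A$ and $\|\e\|_{L^4(|y|\le2A)}^2\lesssim\NN\le\beta^2$. In both cases \eqref{hyp} holds.

We now integrate Proposition~\ref{p:mono}, using $|E|\tau(t_1)\lesssim z_1\beta_1^2$ and $(\|\nabla u\|^2+\tau^{-1})\,dt\lesssim ds$.
\end{proof}

We will use this lemma with three choices of $(\mu,N)$. The first is
\begin{equation}\label{small}
N=|\log\beta_1|^2,\qquad\mu=N/c_0,\qquad\text{so that}\quad A=O^*(\beta^{-1/2}).
\end{equation}
For this choice, $\II=-4KMz\beta+O(\beta)$. Hence on a window with $s_2-s_1\le\beta_1^{-10}$,
\begin{equation}\label{low}
\beta\ge\beta_1(1-C/z_1),\qquad\int_{t_1}^{t_2}\DD\,dt\le1 .
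\end{equation}

\section{Absence of trapped radiation}\label{s:4}

We want to apply the virial identity centered at the origin to $\e$. Its potential part
\[
B(\e)=\int(y\cdot\nabla W)(2|\e|^2+\re\e^2)
\]
contains $z$ times the force exerted by $\e$ on the bubbles, and it has no sign. We show that it is negligible on average in time.

\subsection{One bubble}

\begin{lemma}[Liouville property]\label{l:liou}
Let $\omega\ge0$. Let $\psi_\pm\in H^1_{\rm loc}(\RR^2)$ satisfy $\nabla\psi_\pm\in L^2$ and
\[
(-\Delta+1\mp\omega)\psi_\pm=F_\pm:=Q^2(2\psi_\pm+\psi_\mp).
\]
If $\psi_++\psi_-\perp Q,yQ,|y|^2Q$ and $\psi_+-\psi_-\perp\rho,\Lambda Q,\nabla Q$, then $\psi_\pm=0$.
\end{lemma}

\begin{proof}
We may assume that $\psi_\pm$ are real. They grow at most polynomially, together with their derivatives, so $F_\pm$ are Schwartz functions. Hence $\psi_-$ is a Schwartz function, and so is $\psi_+$ if $\omega<1$. If $\omega>1$, the condition $\nabla\psi_+\in L^2$ forces $\hat F_+$ to vanish on the circle of radius $\sqrt{\omega-1}$, and $\psi_+$ is again a Schwartz function. If $\omega=1$, it forces $\int F_+=0$, so that $\psi_+=c+O(|y|^{-1})$ and $\nabla\psi_+=O(|y|^{-2})$.

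Let $f_1=\psi_++\psi_-+c_1\Lambda Q$ and $f_2=\psi_+-\psi_-+c_2Q$. Since $\la Q,\Lambda^2Q\ra=-\|\Lambda Q\|^2$, we can choose $c_1,c_2$ so that $f_1\perp\Lambda Q$ and $f_2\perp\Lambda^2Q$. All the orthogonality conditions of \eqref{SP} then hold, and by \eqref{null},
\[
L_+f_1=\omega f_2+c_3Q,\qquad L_-f_2=\omega f_1+c_4\Lambda Q .
\]
Multiply these equations by $\Lambda f_1$ and $\Lambda f_2$, add, and integrate over $|y|<R$. As $R\to\infty$, the terms in $c_3$ and $c_4$ tend to zero by orthogonality. So do the boundary terms. For $\omega=1$, the only one which requires a comment is $\frac R2\int_{|y|=R}(f_1-f_2)^2$, and $f_1-f_2$ is a Schwartz function. We obtain $H(f_1,f_2)=0$.

Using logarithmic cut--offs, \eqref{SP} extends to bounded functions with gradient in $L^2$. So $f_1$ and $f_2$ are constant, and they vanish by orthogonality. The conditions $\psi_++\psi_-\perp|y|^2Q$ and $\psi_+-\psi_-\perp\rho$, together with \eqref{prod}, give $c_1=c_2=0$.
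\end{proof}

\subsection{Several bubbles}
Let $R=z^3$ and $B_R=\{|y|<R\}$. For $\psi=(\psi_+,\psi_-)\in H^1(B_R)^2$ and $\omega\in\RR$, set
\[
f_\pm=(-\Delta+1\mp\omega)\psi_\pm-W(2\psi_\pm+\psi_\mp),\qquad\Theta(\psi)=|\psi_+|^2+|\psi_-|^2+\re(\psi_+\bar\psi_-).
\]
Let $d(\psi)$ be the sum, over all $k$, of the moduli of the integrals on $B_R$ of $\psi_++\psi_-$ against $(Q,yQ,|y|^2Q)(y^k)$ and of $\psi_+-\psi_-$ against $(\rho,\Lambda Q,\nabla Q)(y^k)$.

\begin{proposition}[No trapped quasimodes]\label{p:quasi}
For $z$ large enough, and all $\omega$ and $\psi$,
\[
\Big|\int_{B_R}(y\cdot\nabla W)\,\Theta(\psi)\Big|\le\frac18\|\nabla\psi\|_{L^2(B_R)}^2+z^{20}\big(\|f\|_{L^2(B_R)}+d(\psi)\big)^2 .
\]
\end{proposition}

\begin{proof}
Suppose that the inequality fails along a sequence $z\to\infty$. We omit the index and pass freely to subsequences. Exchanging $\psi_+$ and $\psi_-$ if necessary, we assume $\omega\ge0$. We normalize by $\|\nabla\psi\|^2+z^{20}(\|f\|+d(\psi))^2=1$, so that the left hand side is at least $\frac18$. As in \eqref{hardy},
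\begin{equation}\label{hq}
\|e^{-|y^k|/4}\psi\|_{L^2(B_R)}\lesssim1,\qquad\|\psi\|_{L^2(|y|<r)}\lesssim r\sqrt{\log r}\quad(2z\le r\le R).
\end{equation}
Let $m=\max_k\|e^{-|y^k|/2}\psi\|_{L^2(B_R)}$. The left hand side is $O(zm^2)$, so $m\gtrsim z^{-1/2}$.

\step1{The case $z^2|\omega-1|\to\infty$} Here the wave emitted by one bubble has spread out when it reaches another one. Let $\ell_\pm=|1\mp\omega|^{1/2}$, so that $\ell_-\ge\ell_+\gg1/z$. Let $G_\pm$ be the decaying or outgoing fundamental solution of $-\Delta+1\mp\omega$, namely $\frac1{2\pi}K_0(\ell_\pm|y|)$ or $\frac i4H_0^{(1)}(\ell_+|y|)$. In all cases, $|G_\pm(y)|\lesssim(\ell_+|y|)^{-1/2}$. With $\vartheta=\theta(2|y|^2/R^2)$,
\[
\vartheta\psi_\pm=G_\pm*\Big(\sum_lQ_l^2\,\vartheta(2\psi_\pm+\psi_\mp)+\vartheta f_\pm-[\Delta,\vartheta]\psi_\pm\Big).
\]
Choose $k$ realizing $m$, and estimate each term in the norm $\|e^{-|y^k|/2}\cdot\|$.
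\begin{itemize}
\item The term $f$ contributes $O(z^{1/2}R^{1/2}z^{-10})=o(m)$.
\item The commutator is $O(\sqrt{\log z})$ in $L^1$ by \eqref{hq}, and is supported where $|y|\approx R$. It contributes $O((\ell_+R)^{-1/2}\sqrt{\log z})=o(m)$.
\item A bubble $l\ne k$ contributes $O((\ell_+z)^{-1/2}m)=o(m)$, by a Hilbert--Schmidt bound.
\item The bubble $k$ contributes $O(\ell_+^{-1/2}m)$.
\end{itemize}
In particular $\ell_+$ is bounded, and $\omega\to\omega_\infty$. In the space $\mathcal H=L^2(e^{-|y|}dy)$, the function $\Psi=m^{-1}(\vartheta\psi)(\cdot+z\ek)$ has norm $1+o(1)$ and satisfies
\begin{equation}\label{LS}
\Psi_\pm=G_\pm*F_\pm+o(1),\qquad F_\pm=Q^2(2\Psi_\pm+\Psi_\mp).
\end{equation}

If $\omega_\infty\ne1$, the operators in \eqref{LS} converge in Hilbert--Schmidt norm. So $\Psi$ converges strongly to a nonzero exact solution of \eqref{LS}, still denoted by $\Psi$. It decays exponentially if $\omega_\infty<1$. If $\omega_\infty>1$, then $G_-$ is real, and
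\[
\im\int\bar F_+\Psi_+=\im\int Q^2\bar\Psi_-\Psi_+=-\im\int\bar F_-\Psi_-=0 .
\]
The left hand side is a positive multiple of the integral of $|\hat F_+|^2$ on the circle of radius $\ell_+$. Thus $\hat F_+$ vanishes on this circle, and $\Psi_+\in H^1$.

If $\omega_\infty=1$, we write $G_+=c-\frac1{2\pi}\log|y|+O(\ell_+|y|)$, with $|c|\to\infty$. By \eqref{LS}, $c\int F_+$ is bounded. Again $\Psi$ converges strongly to a nonzero limit, for which $\int F_+=0$ and $\Psi_+={\rm const}-\frac1{2\pi}\log|\cdot|*F_+$. So $\nabla\Psi_+\in L^2$.

Since $d(\psi)=o(m)$, in every case the limit contradicts Lemma~\ref{l:liou}.

\step2{The case where $\delta=z^2(1-\omega)$ converges} By \eqref{hq}, $\psi(\cdot+z\ek)$ is bounded in $H^1_{\rm loc}$. Its weak limits vanish by Lemma~\ref{l:liou} with $\omega=1$, so $m\to0$. Writing $y=y^k+z\ek$, we see that it suffices to prove
\begin{equation}\label{force}
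z\int(\ek\cdot\nabla Q_k^2)\,\Theta(\psi)\to0 .
\end{equation}

Let $\tilde\psi(y)=\psi(zy)$. On compact subsets of $\mathcal O=\RR^2\setminus\{\eo,\dots,{\rm e}_K\}$, we have in $L^2$
\[
\tilde\psi=O(\sqrt{\log z}),\qquad(-\Delta+\delta)\tilde\psi_+=O(z^{-9}),\qquad(-\Delta+z^2(1+\omega))\tilde\psi_-=O(z^{-9}).
\]
Two applications of the Caccioppoli inequality give $\nabla\tilde\psi_-\to0$ and $z\tilde\psi_-\to0$ in $L^2_{\rm loc}(\mathcal O)$.

Let $c$ be the mean of $\tilde\psi_+$ on $\{|y|<2\}$. Then $\tilde\psi_+-c$ is bounded in $H^1_{\rm loc}(\RR^2)$, and the equation shows that $\delta c$ is bounded. Let $\Psi$ be a weak limit of $\tilde\psi_+-c$. Then $\nabla\Psi\in L^2$, and $(-\Delta+\lim\delta)\Psi$ is constant on $\mathcal O$. Points have zero capacity, so it is constant on $\RR^2$. Taking the Fourier transform of $\nabla\Psi$, we find $\nabla\Psi=0$, hence $\Psi=0$. By interior regularity, $\tilde\psi_+-c\to0$ in $H^1_{\rm loc}(\mathcal O)$.

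Now let $\vartheta=\theta(9|y^k|^2/(\kappa z)^2)$ and $\pa=\ek\cdot\nabla$. Multiply the equations of $\psi_\pm$ by $\vartheta\,\pa\bar\psi_\pm$, add, and integrate the real part. Since $\int\pa\vartheta=0$, we obtain
\[
\Big|\int\pa(\vartheta W)\,\Theta(\psi)\Big|\lesssim\int|\nabla\vartheta|\big(|\nabla\psi|^2+|\psi_-|^2\big)+\frac{|\delta|}{z^2}\Big|\int\pa\vartheta\,\big(|\psi_+|^2-|c|^2\big)\Big|+z^{-10}.
\]
After rescaling, $\nabla\vartheta$ is supported in a fixed compact subset of $\mathcal O$. So the right hand side is $o(1/z)$. The left hand side differs from the integral in \eqref{force} by an exponentially small quantity, and \eqref{force} follows.
\end{proof}

\subsection{Decay of the remainder}

\begin{lemma}\label{l:dec}
Consider a window with $s_2-s_1=S:=\beta_1^{-10}$. At some $s\in J=[s_1+S/2,s_2]$,
\begin{equation}\label{good}
\|\nabla\e\|^2+\|\e\|_{L^2(|y|\le\beta^{-2})}^2\le\beta^{5/2}.
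\end{equation}
\end{lemma}

\begin{proof}
We make the choice \eqref{small}. Since $P$ is negligible for $|y|\ge A$,
\begin{equation}\label{ext}
\int_{|y|\ge A}|\nabla\e|^2+A^{-2}\int_{A\le|y|\le\sqrt2A}|\e|^2\lesssim\lam^2\DD+\beta^{10}.
\end{equation}

\step1{Virial identity for $\e$} Let $\mathcal J=\im\int\theta(q)\,\bar\e\,y\cdot\nabla\e$. Then $|\mathcal J|\lesssim A\NN\le1$. We differentiate it using \eqref{eq}. The phase and the scaling leave $\im\int\bar\e\,y\cdot\nabla\e$ invariant. Hence the term $\gamma_s\e$ drops out, and the term $\lsl\Lambda\e$ contributes only where $\theta'\ne0$. There, this term and $\pa_s\theta(q)$ produce $O(\beta A|\e||\nabla\e|)$, and $\beta A=O^*(A^{-1})$. All the terms due to the cut--off are therefore controlled by \eqref{ext}, up to a power of $z$. The term $f$ contributes $O^*(\beta^2\|\nabla\e\|)$ by \eqref{hardy}. Thus
\[
\mathcal J_s=2\|\nabla\e\|^2+B(\e)+O(\|\e\|_{L^4}^4)+O^*\big(\lam^2\DD+\beta^2\|\nabla\e\|+\beta^{10}\big).
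\]
Integrating, and using \eqref{low}, we get
\begin{equation}\label{v1}
\int_J\|\nabla\e\|^2ds\le\Big|\int_JB(\e)\,ds\Big|+O^*(\beta_1^4S).
\end{equation}

\step2{Freezing the coefficients} Take a partition of unity $\sum_n\vartheta_n(s)^2=1$ by translates of a bump function of width $S_0=\beta_1^{-1/4}$. Fix $n$ with ${\rm supp}\,\vartheta_n\subset J$. On this support, $z(s)$ differs from a constant $z_n$ by at most $\beta_1^{1/2}$. Let $W_n$ and $R=z_n^3$ correspond to $z_n$. By \eqref{eq}, $w=\vartheta_n\e$ solves
\[
iw_s+\Delta w-w+W_n(2w+\bar w)=\tilde f,\qquad\|\tilde f\|_{L^2(B_R)}=O^*\big(\beta^{1/4}\|\nabla\e\|+\beta^2\big).
\]
Here we used \eqref{hardy} for the terms $\vartheta_n'\e$, $(\gamma_s-1)\e$, $\lsl\Lambda\e$ and $(W-W_n)\e$, and the bound $\|\e\|_{L^6}^3\lesssim\|\e\|\,\|\nabla\e\|^2$ for the cubic term. Replacing $z(s)$ by $z_n$ and $\RR^2$ by $B_R$ changes the integrals in \eqref{orthk} by $O^*(\beta^{1/2}\|\nabla\e\|)$, and it changes $B(\e)$ by $O^*(\beta^{1/2}\|\nabla\e\|^2)$.

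Write $(w,\bar w)(s)=(2\pi)^{-1/2}\int e^{-i\omega s}(\psi_+,\psi_-)(\omega)\,d\omega$ and apply Proposition~\ref{p:quasi} for each $\omega$. By Plancherel's theorem,
\[
\Big|\int\vartheta_n^2B(\e)\,ds\Big|\le\frac14\int\vartheta_n^2\|\nabla\e\|^2ds+\int_{{\rm supp}\,\vartheta_n}O^*\big(\beta^{1/2}\|\nabla\e\|^2+\beta^4\big)\,ds .
\]

\step3{Conclusion} We sum over $n$. The two ends of $J$ contribute $O(S_0z\beta^2)$. By \eqref{v1} and \eqref{low},
\[
\frac1S\int_J\|\nabla\e\|^2ds=O^*(\beta_1^4),\qquad\frac1S\int_J\lam^2\DD\,ds\le\beta_1^{10}.
\]
So at some $s\in J$ we have both $\|\nabla\e\|^2=O^*(\beta^4)$ and $\lam^2\DD\lesssim\beta^{10}$. At this time, \eqref{hardy} gives $\|\e\|_{L^2(|y|\le A)}^2=O^*(\beta^3)$. By \eqref{ext} and the logarithmic Hardy inequality in $\{|y|\ge A\}$, we also have $\|\e\|_{L^2(A\le|y|\le\beta^{-2})}^2=O^*(\beta^6)$.
\end{proof}

\section{Forward uniform estimates}\label{s:5}

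\subsection{Closing the bootstrap}

\begin{proposition}[Only one way out]\label{p:trap}
Let $C_*$ be large and then $\beta_0$ small. Let $u_0\in H^1_K$ have a decomposition \eqref{dec}--\eqref{orth} such that
\begin{equation}\label{init}
\tfrac12\beta_0\le\beta\le2\beta_0,\quad|X_\pm|<1,\quad|a|<C_*\beta^2,\quad\|\e\|_{H^1}^2\le\beta^{5/2},\quad\lam^2|E|\le\beta^4 .
\end{equation}
Then \eqref{BS} holds until the first time at which $|X_+|=1$. If there is no such time, we say that $u$ is \emph{trapped}. A trapped solution has a finite maximal time $T$, which corresponds to $s=\infty$. It satisfies $\int^\infty\omega_*\,ds=\infty$ and
\begin{equation}\label{T}
T-t=\frac{\lam^2z}{4\beta}\big(1+O(z^{-1})\big),\qquad\NN\lesssim\frac{\beta^2}z .
\end{equation}
\end{proposition}

\begin{proof}
We work on the maximal interval where \eqref{BS} holds. Call a time \emph{good} if \eqref{good} holds and $\lam^2|E|\le\beta^4$. The time $t=0$ is good.

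\step1{From one good time to the next} Let $t_1$ be good and let $s_2-s_1\le\beta_1^{-10}$. We claim that on $[t_1,t_2]$,
\begin{equation}\label{claim}
|\beta/\beta_1-1|\lesssim1/z_1,\qquad\NN\lesssim\beta^2/z,\qquad\lam^2|E|\lesssim\beta^4 .
\end{equation}
By continuity, we may assume that $\frac12\beta_1\le\beta\le2\beta_1$. Set $T'=t_2+\rr(t_2)^2/(4z_1\beta_1)$. By \eqref{ode}, $\tau\approx\rr^2/(z\beta)$, so $[t_1,t_2]$ is a window. The bound on $\lam^2|E|$ holds because $\rr=\lam z$ decreases. The lower bound on $\beta$ is \eqref{low}.

We now apply Lemma~\ref{l:I} with $N=|\log\beta_1|^2$ and $\mu=\beta_1^{-2}$. Then $A\approx\sqrt z\,\beta^{-3/2}$, so that
\[
\beta^{-4/3}\ll A\ll\beta^{-2},\qquad A\ll\mu .
\]
Hence $\NN\lesssim\QQ_\chi$, and $\QQ_\chi(t_1)\lesssim\beta_1^{5/2}$ by \eqref{good}. Dividing \eqref{I1} and \eqref{I2} by $\mu$, we obtain
\[
KM\beta^2+\tfrac12\QQ_\chi\le KM\beta_1^2+C\beta_1^2/z_1 .
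\]
Together with the lower bound on $\beta$, this proves \eqref{claim}.

If $s_2-s_1=\beta_1^{-10}$, Lemma~\ref{l:dec} provides a time $t_1'$ in the second half of the window where \eqref{good} holds. Since $\rr_s/\rr\approx-\beta/z$, we have $\rr(t_1')\le\beta_1\rr(t_1)$. So $t_1'$ is good.

\step2{Improvement of \eqref{BS}} By iteration, the last two bounds of \eqref{claim} hold as long as \eqref{BS} does. The conservation of mass and \eqref{mass} with $\chi=1$ give $\beta+\|\e\|_{H^1}\lesssim\beta_0$. By \eqref{a}, $|a|\lesssim\beta^2$. None of these constants depends on $C_*$, which we now fix. By \eqref{ode}, $|X_-|$ is strictly decreasing whenever it equals $1$, so it cannot reach this value. On bounded intervals of $s$, $|\log\lam|$ and $|\log\beta|$ stay bounded, so the solution and its decomposition persist. Thus \eqref{BS} can only fail through $|X_+|=1$.

\step3{Trapped solutions} For a trapped solution, step 1 produces good times $t_n$ with $s_{n+1}-s_n\ge\frac12\beta_n^{-10}$. This gives $\int^\infty\omega_*\,ds=\infty$. On $[t_n,t_{n+1}]$ we have $z\beta=z_n\beta_n(1+O(1/z_n))$, and $\rr(t_{n+1})\le\beta_n\rr(t_n)$. Now integrate $dt=-d\rr^2/(4z\beta(1+O(\beta)))$ from a time $t\in[t_n,t_{n+1}]$. The interval $[t,t_{n+2}]$ gives the main term of \eqref{T}. The later intervals give a geometric series of relative size $O(\beta_n^2)$. Finally $\lam\to0$, so $T$ is the blow up time.
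\end{proof}

\subsection{Selection of the initial data}\label{s:sel}
For $\sigma\in[-1,1]$, set $\lam=1$, $\gamma=0$ and $\beta=\beta_0$, and determine $z$ and $b$ by $X_+=\frac9{10}\sigma$ and $X_-=0$. For small $a$, $\pa_aE(P)=-\frac18K\nu M+o(1)$. By \eqref{SM}, there is a unique $a=O(\beta_0^2)$ such that $E(P)=0$, and it is continuous in $\sigma$. Let $\varphi_\sigma=P$. By \eqref{SM},
\[
\|\varphi_\sigma\|^2=KM\big(1+\beta_0^2+o(\beta_0^2)\big)\in(KM,KM+\alpha).
\]

Let $r_0$ be small and let $\tilde\varphi_\sigma$ be as in Theorem~\ref{thm}. Then $\tilde\varphi_\sigma$ satisfies \eqref{init}, its mass lies in $(KM,KM+\alpha)$, and $\pm X_+(0)>\frac45$ for $\sigma=\pm1$. We use a connectedness argument, as in \cite{CMM,MaRa}. Let $\Sigma_\pm$ be the set of $\sigma$ such that $|X_+|$ reaches $1$, and does so for the first time with $X_+=\pm1$. These two sets are disjoint. By \eqref{ode} the exit is transverse, so they are open, by continuous dependence on the data. If $|X_+(0)|>\frac45$, then \eqref{ode} shows that $|X_+|$ increases at a rate $\gtrsim\omega_*$. Such a solution cannot be trapped, and therefore $\pm1\in\Sigma_\pm$. As $[-1,1]$ is connected, some $\sigma$ belongs to neither set. The corresponding solution is trapped.

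\section{The log--log law}\label{s:6}

In this section $u$ is a trapped solution, $T'=T$, $\tau=T-t$ and $\varpi=z/\beta$. By \eqref{T},
\begin{equation}\label{lam}
\lam^2=\frac{4\tau}\varpi\big(1+O(z^{-1})\big).
\end{equation}

\subsection{Rate of emission}

\begin{lemma}\label{l:rate}
There are $\delta,c,C>0$, depending only on $K$, such that the following holds if $\beta_0$ is small. For every $t_1\in[0,T)$, there is $t_2\in(t_1,T)$ such that $|\beta/\beta_1-1|\le\delta$ on $[t_1,t_2]$ and
\[
\beta(t_2)=(1-\delta)\beta_1,\qquad e^{c\varpi_1}\le s_2-s_1\le e^{C\varpi_1},\qquad\int_{t_1}^{t_2}\!\!\int_{|x|^2\ge C\varpi_1\tau}|\nabla u|^2\le Cz_1\beta_1 .
\]
\end{lemma}

\begin{proof}
Let $[t_1,t_2]$ be any interval on which $\varrho=\beta/\beta_1$ satisfies $|\varrho-1|\le\delta$, and let $S=s_2-s_1$. By \eqref{lam}, it is a window.

\step1{A family of monotonicity formulas} For a constant $\LL\ge1$, take $\mu=\LL\varpi_1$ and $N=c_0\mu$. Then $A\approx\sqrt\LL\,\varpi\le\beta^{-5/4}$, if $\beta_0$ is small depending on $\LL$. By \eqref{I1} and \eqref{T}, $\II=KMz_1\beta_1(\LL\varrho^2-4\varrho)+O(\LL\beta_1)$. So \eqref{I2} gives, at time $t_2$,
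\begin{equation}\label{fam}
KMz_1\beta_1(\varrho-1)\big(\LL(\varrho+1)-4\big)+c_0\int_{t_1}^{t_2}\DD\,dt\le C\LL\beta_1+Ce^{-c_0\LL\varpi_1/5}S .
\end{equation}
The first term changes sign between $\LL=1$ and $\LL\ge4$. Using both values, we obtain
\begin{equation}\label{two}
\varrho(t_2)=1-\delta\ \Rightarrow\ S>e^{c_0\varpi_1/6},\qquad\varrho(t_2)=1+\delta\ \Rightarrow\ S>e^{c_0\LL\varpi_1/6}\quad(\LL\ge4).
\end{equation}
Moreover,
\begin{equation}\label{diss}
S\le e^{c_0\LL\varpi_1/6}\ \Rightarrow\ \int_{t_1}^{t_2}\DD\,dt\lesssim\LL z_1\beta_1 .
\end{equation}

\step2{The cluster must radiate} We claim that if $\delta$ is small, then for some $C_1$ independent of $\LL$,
\begin{equation}\label{carl}
S\le e^{C_1\sqrt\LL\,\varpi_1}\Big(1+\int_{t_1}^{t_2}\DD\,dt\Big).
\end{equation}
Set $b_1=2/\varpi_1$ and $\ell=\sqrt{2b_1\tau}$, so that $\ell/\lam=1+O(\delta)$ by \eqref{lam}. In this step only, let $y=x/\ell$ and $ds'=dt/\ell^2\approx ds$, and write $u=\ell^{-1}e^{-ib_1|y|^2/4}w(s',y)$. Then
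\[
iw_{s'}+\Delta w+\tfrac14b_1^2|y|^2w+|w|^2w=0,\qquad q=\frac{4|y|^2}{\LL\varpi_1^2}.
\]
Let $r_j=z_1+\frac j{10}|\log\beta_1|$. We have $|w|\le p+e$, where $p$ and $e$ are $|P|$ and $|\e|$ rescaled by $\ell/\lam$. Recall that $z_1\approx|\log\beta_1|$. For $\delta$ small, the decay of $Q$ and the bound $\NN\le\beta^2$ give
\begin{equation}\label{tail}
p^2\le\beta_1^{1.15}\ \ \text{for }|y|\ge r_6,\qquad\int_{r_7\le|y|\le r_9}|w|^2\ge\beta_1^{1.7},\qquad\|e\|_{L^4(q\le2)}^2\lesssim\beta_1^2 .
\end{equation}
For the second bound, consider the unit ball centered at $r_8\eo$. There $P_k=Q_k(1+O^*(\beta))$ for all $k$, so no cancellation occurs and $p\ge\beta_1^{0.83}$.

Let $n\ge20$ be a large absolute constant, let $\eta=\beta_1^{1.1}$, and define
\[
\Phi=n\la y\ra+\tfrac12\eta|y|^2,\qquad\phi=\theta(q)^2e^{2\Phi},\qquad F=\theta(q)e^\Phi w,\qquad\mathcal K=2\im\int\bar w\,\nabla\phi\cdot\nabla w .
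\]
On the support of $\theta(q)$, we have $\Phi\lesssim\sqrt\LL\,\varpi_1$ and $|\nabla\Phi|+\Delta\Phi\lesssim n$. In particular $|\mathcal K|\le e^{C\sqrt\LL\,\varpi_1}$. The virial identity reads
\[
\mathcal K_{s'}=\int4\nabla^2\phi(\nabla w,\nabla\bar w)-\Delta^2\phi\,|w|^2+b_1^2(y\cdot\nabla\phi)|w|^2-\Delta\phi\,|w|^4 .
\]
Terms in which $\theta(q)$ is differentiated are supported in $\{1\le q\le2\}$. They are bounded by $e^{C\sqrt\LL\,\varpi_1}\ell^2\DD$. Up to such terms, the first two integrals equal
\[
4\|2\nabla\Phi\cdot\nabla F+\Delta\Phi\,F\|^2+8\int\nabla^2\Phi(\nabla F,\nabla\bar F)+\int\big(8\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-2\Delta^2\Phi\big)|F|^2 .
\]
This is the commutator identity of \cite{EKPV}, and it is checked by integration by parts. The third integral is nonnegative, up to the same terms, since $y\cdot\nabla\Phi\ge0$. Next, $\nabla^2\Phi\ge\eta\,{\rm Id}$, and for $|y|\ge1$ and $n$ large,
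\[
8\nabla^2\Phi(\nabla\Phi,\nabla\Phi)-2\Delta^2\Phi\ge4n^2\big(\eta+n\la y\ra^{-3}\big)-Cn\la y\ra^{-3}\ge4n^2\eta .
\]
Finally, by \eqref{tail}, the quartic term is at most
\[
Cn^2\int(p^2+e^2)|F|^2\lesssim\beta_1^{1.15}\|F\|_{H^1}^2+\int_{|y|\le r_6}|F|^2 .
\]
Since $\beta_1^{1.15}\ll\eta$, we arrive at
\[
\mathcal K_{s'}\ge\eta\|F\|^2-Ce^{2nr_6}-e^{C\sqrt\LL\,\varpi_1}\ell^2\DD .
\]
By \eqref{tail}, $\eta\|F\|^2\ge\beta_1^{2.8}e^{2nr_7}\ge\beta_1^{-1}e^{2nr_6}$. Hence $\mathcal K_{s'}\ge1-e^{C\sqrt\LL\,\varpi_1}\ell^2\DD$, and \eqref{carl} follows by integration.

\step3{Conclusion} Fix $\LL\ge4$ such that $C_1\sqrt\LL<c_0\LL/12$. By \eqref{diss} and \eqref{carl}, no interval as above has $S=e^{c_0\LL\varpi_1/6}$. So the maximal such interval is shorter than this. By \eqref{two}, it ends with $\varrho=1-\delta$ and has $S>e^{c_0\varpi_1/6}$. The last estimate of the lemma is \eqref{diss}.
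\end{proof}

\subsection{End of the proof of Theorem~\ref{thm}}
Let $u$ be the trapped solution selected in Sect.~\ref{s:sel}. Iterating Lemma~\ref{l:rate} from $t=0$, we obtain times $t_n\uparrow T$ with $\beta_{n+1}=(1-\delta)\beta_n$. In particular $\beta\to0$ and $z\to\infty$ as $t\uparrow T$.

\step1{Speed and distance} We have $1+\frac\delta2\le\varpi_{n+1}/\varpi_n\le2$, and by \eqref{lam},
\[
\log\frac{\tau(t_n)}{\tau(t_{n+1})}\approx\frac{s_{n+1}-s_n}{\varpi_n}.
\]
By Lemma~\ref{l:rate}, for $t\in[t_n,t_{n+1}]$ and $n$ large, $|\log\tau|$ lies between $e^{c'\varpi_n}$ and $e^{C'\varpi_n}$. Thus
\[
\varpi(t)\approx\log|\log(T-t)| .
\]
With \eqref{lam} and $\|\nabla\e\|\to0$, this proves \eqref{t2}. By \eqref{BS2}, $\kappa z\sim2\log\varpi$, which is \eqref{t3}. It follows that $x_k(t)\to0$.

\step2{Convergence away from the origin} Let $R_n^2=C\varpi_n\tau(t_n)$, with $C$ as in Lemma~\ref{l:rate}. This sequence decreases to $0$. Summing the last estimate of that lemma, we get
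\begin{equation}\label{grad}
\int_{t_n}^T\int_{|x|\ge R_n}|\nabla u|^2\lesssim z_n\beta_n\to0 .
\end{equation}
By the Gagliardo--Nirenberg inequality, $u\in L^4([t_n,T)\times\{|x|\ge R_n\})$. Let $\theta_n=\theta(|x|^2/R_n^2)$. Then $(i\pa_t+\Delta)((1-\theta_n)u)$ belongs to $L^{4/3}_{t,x}+L^1_tL^2_x$ on $[t_n,T)$. By the Strichartz estimates, $(1-\theta_n)u(t)$ converges in $L^2$ as $t\uparrow T$. These limits define a function $u^*\in L^2$.

\step3{Mass at the origin} We have $|\frac d{dt}\int\theta_n^2|u|^2|\lesssim R_n^{-1}\|\nabla u\|_{L^2(|x|\ge R_n)}$. By \eqref{grad}, the variation of $\int\theta_n^2|u|^2$ on $[t_n,T)$ is $O(\sqrt{z_n\beta_n/\varpi_n})$, which tends to $0$. At time $t_n$ we have $R_n/\lam\approx\varpi_n\ll\beta_n^{-4/3}$, so $\int\theta_n^2|u(t_n)|^2=KM+o(1)$ as $n\to\infty$.

Let $U(t)$ be the sum of ground states in \eqref{t1}. For fixed $n$ and as $t\uparrow T$, we have $\|\theta_nU\|^2\to KM$, and $\la\theta_n^2U,u-U\ra\to0$ because $\NN\to0$. Therefore
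\[
\lim_{n\to\infty}\limsup_{t\uparrow T}\|\theta_n(u-U)(t)\|=0 .
\]
Together with step 2, this proves \eqref{t1}. The conservation of mass gives $\|u^*\|^2=\|u_0\|^2-KM>0$. Theorem~\ref{thm} is proved. \qed

\subsection{Proof of Corollary~\ref{cor}}
For large $R$, let $f_\sigma=c_\sigma\theta(|x|^2/R^2)\varphi_\sigma$, where $c_\sigma>0$ is chosen so that $E(f_\sigma)=0$. This is a continuous curve in $H^1_K$ made of $C_c^\infty$ functions. It converges to $\varphi_\sigma$ in $H^1$ as $R\to\infty$, uniformly in $\sigma$. For $c>0$, the energy of $cf_\sigma$ has the sign of $1-c$. It remains to apply Theorem~\ref{thm} to the curve $cf_\sigma$, with $c$ equal or close to $1$. \qed

\end{document}
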